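\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Few operators: An explicit solution to the finite-dimensional basis problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Every $n$-dimensional normed space has a basis with basis constant at most $\sqrt{n}$.
In the early 1980s, Gluskin and Szarek used random polytopes to show that this estimate is essentially sharp, but their method does not identify an example.
In this paper, for every $\epsilon>0$, we construct in deterministic polynomial time an $n$-dimensional space with basis constant at least $n^{1/2-\epsilon}$.
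In fact, every norm-one operator on this space is the sum of a multiple of the identity, an operator of rank $o(n)$, and an operator of spectral norm at most $n^{-1/2+\epsilon}$.
The same space therefore has nearly the largest possible asymmetry, and is nearly as far as possible from admitting a complex structure.
The main tool is the \textit{robust width property} from compressed sensing.
We use its constants to tell polytopes apart, and thereby force every bounded operator to nearly preserve a prescribed collection of subspaces.
\end{abstract}

\section{Introduction}

Let $X$ denote $\R^n$ equipped with some norm, and let $\|T\|_X$ denote the norm of a linear operator $T\colon X\rightarrow X$.
Each ordered basis of $X$ determines partial sum projections $P_1,\ldots,P_n$, and the \textit{basis constant} of $X$ is the infimum of $\max_j\|P_j\|_X$ over all bases.
By John's theorem, this is at most $\sqrt{n}$.
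The \textit{finite-dimensional basis problem} asked whether it is bounded independently of $X$ and $n$, and Gluskin~\cite{Gluskin:81} and Szarek~\cite{Szarek:83} showed that it is not.
To see what goes wrong, note that two kinds of operators are well behaved on every space:
\begin{itemize}
\item[(i)]
multiples of the identity, and
\item[(ii)]
operators of norm at most $n^{-1/2}$ with respect to the John ellipsoid.
\end{itemize}
On a suitable random space, there is little else.
Writing $s_k$ for the $k$th largest singular value, such a space satisfies
\begin{equation}
\label{eq.few}
\min_{\lambda\in\R}s_k(T-\lambda I)
\leq\theta\,\|T\|_X
\qquad
\forall T\colon X\rightarrow X,
\end{equation}
where $k$ is a small fraction of $n$ and $\theta$ is of order $n^{-1/2}$.
One says that $X$ has \textit{few operators}.
In particular, every projection of rank $\lfloor n/2\rfloor$ has norm at least $1/(2\theta)$.
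However, the proof is a union bound over all operators, and it offers no way to exhibit such a space.

In this paper, we construct explicit spaces which satisfy \eqref{eq.few} with $k=o(n)$ and $\theta=n^{-1/2+\epsilon}$ for any given $\epsilon>0$.
The exponent $1/2$ is best possible.
As in~\cite{GuruswamiLR:10,Indyk:07}, \textit{explicit} means that a deterministic algorithm produces the object in time polynomial in $n$; our algorithm lists at most $7n$ rational vectors whose absolute convex hull is the unit ball.

Section~2 recalls the random constructions and the sources of our tools.
Section~3 states the main result and reduces it to the construction of seven matrices, which we call \textit{incomparable labels}.
In Section~4, we study a family of sparse matrices with the robust width property, and in Section~5, we perturb them to obtain the labels.
Section~6 proves that the labels are incomparable, and Section~7 describes what remains open.

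Throughout, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ denote the spectral, Frobenius and nuclear norms, and $B_1$ is the unit $\ell_1$ ball.
A vector is \textit{$t$-sparse} if it has at most $t$ nonzero entries, and $x_S$ is obtained from $x$ by zeroing the entries outside $S$.
Logarithms are base $2$, and $C$ denotes an absolute constant which may change from line to line.

\section{Perspective: Random polytopes and explicit sections}

The spaces of Gluskin and Szarek are random quotients of $\ell_1^N$, meaning that the unit ball is the absolute convex hull of $N$ vectors, most of which are drawn at random.
Gluskin~\cite{Gluskin:81} obtained basis constants of order $\sqrt{n/\log n}$, and Szarek~\cite{Szarek:83} obtained the optimal order $\sqrt{n}$.
Mankiewicz~\cite{Mankiewicz:84} then found spaces with asymmetry of order $\sqrt{n}$, and Szarek~\cite{Szarek:86} isolated the few-operators phenomenon and applied it to complex structures.
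See~\cite{MankiewiczT:03} for a survey.
The general problem of making the random constructions of this subject explicit is discussed in Section~4 of~\cite{Szarek:06}, and the lack of explicit substitutes for Gluskin's polytopes is stressed again in the recent survey~\cite{LassakS:26}.
We know of no earlier explicit spaces with basis constant $n^c$ for any $c>0$.

Derandomization has been more successful for Euclidean sections of $\ell_1^N$.
The null space of a matrix $\Phi$ with $N$ columns has \textit{distortion} at most $\Delta$ if $\Phi$ satisfies the \textit{width property}:
\begin{equation*}
\tag{$\Delta$-WP}
\|x\|_2\leq\frac{\Delta}{\sqrt{N}}\|x\|_1
\qquad
\forall x\in\operatorname{ker}(\Phi).
\end{equation*}
We will use one random and one explicit result of this kind:

\begin{theorem}[Kashin~\cite{Kashin:77}, cf.\ Chapter~6 in~\cite{Pisier:89}]
\label{thm.kashin}
A uniformly random subspace of $\R^d$ of any given dimension at most $3d/4$ has distortion at most $C$ with probability at least $0.9$.
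\end{theorem}

\begin{theorem}[Theorem~1.1 in~\cite{GuruswamiLR:10}]
\label{thm.glr}
For every $\eta=\eta(N)$, one can construct in deterministic polynomial time an integer matrix whose null space in $\R^N$ has dimension at least $(1-\eta)N$ and distortion $(\eta^{-1}\log\log N)^{O(\log\log N)}$.
\end{theorem}

The width property says that the columns of $\Phi$ satisfy no short linear relation.
To characterize recovery from noisy data, Cahill and Mixon~\cite{CahillM:14} introduced the \textit{robust width property}, which also excludes short relations that hold approximately.
We use it in the following form:
\begin{equation*}
\tag{$\Delta$-RWP}
\|x\|_2\leq\Delta\bigg(\frac{\|x\|_1}{\sqrt{N}}+\|\Phi x\|_2\bigg)
\qquad
\forall x\in\R^N.
\end{equation*}
Up to factors of $2$, this is their $(\rho,\alpha)$-robust width property over $B_1$ with $\rho=\Delta/\sqrt{N}$ and $\alpha=1/\Delta$.
By Cauchy--Schwarz, $\Delta$-RWP implies
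\begin{equation}
\label{eq.sparse}
\|x\|_2\leq2\Delta\|\Phi x\|_2
\qquad
\mbox{for every $N/(4\Delta^2)$-sparse $x$.}
\end{equation}
Also, if $\Phi^*\Phi$ is an orthogonal projection, then $\Delta$-WP implies $(\Delta+1)$-RWP, as one sees by applying WP to $x-\Phi^*\Phi x$.

The connection to \eqref{eq.few} is as follows.
A bounded operator between quotients of $\ell_1^N$ lifts to a matrix whose columns are nearly sparse, and which sends relations to relations.
If the source has short relations which hold more accurately than the robust width property of the target allows, then the lift must nearly annihilate them.
If these relations in turn form a matrix with the robust width property, then the rows of the lift must be small.
Thus robustness serves as an obstruction to bounded operators.
This only works in one direction, and most of our effort goes into a second obstruction for the other direction.

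Several ingredients are borrowed.
The matrices in Section~4 are real Tanner codes~\cite{Tanner:81}, and Lemma~\ref{lemma.rwp} is a robust form of the spread-boosting argument of Guruswami, Lee and Razborov~\cite{GuruswamiLR:10} and Guruswami, Lee and Wigderson~\cite{GuruswamiLW:08}.
Lemma~\ref{lemma.closure} is the usual pruning argument for expanders (see~\cite{Upfal:94}, for example).
Our second obstruction is motivated by the observation of Guruswami, Manohar and Mosheiff~\cite{GuruswamiMM:22} that null spaces of sparse random matrices contain highly compressible vectors.
Finally, it is classical that a few subspaces can encode the commutant of a family of matrices~\cite{Brenner:67}, and the idea of marking linear data with different norms appears in constructions of spaces without unconditional structure~\cite{KomorowskiT:95}.

\section{Main result}

\begin{theorem}
\label{thm.main}
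For every $\epsilon>0$, there is a deterministic polynomial-time algorithm which, given any sufficiently large $n$, outputs at most $7n$ vectors in $\mathbb{Q}^n$ whose absolute convex hull is the unit ball of a space $X$ satisfying \eqref{eq.few} with
\[
k=\bigg\lceil\frac{n}{\log^2n}\bigg\rceil,
\qquad
\theta=n^{-1/2+\epsilon}.
\]
\end{theorem}

Before proving this, we record explicit versions of the results of Gluskin, Szarek and Mankiewicz:

\begin{corollary}
\label{cor.main}
For large $n$, the space $X$ in Theorem~\ref{thm.main} has the following properties:
\begin{itemize}
\item[(a)]
Every projection of rank between $k$ and $n-k$ has norm at least $\frac{1}{2}n^{1/2-\epsilon}$.
In particular, the basis constant of $X$ is at least $\frac{1}{2}n^{1/2-\epsilon}$.
\item[(b)]
Every operator $T$ with $T^2=-I$ has norm at least $\frac{1}{2}n^{1/2-\epsilon}$.
\item[(c)]
Every compact subgroup of $\operatorname{GL}_n(\R)$ which commutes only with multiples of the identity has a member of norm at least $\frac{1}{10}n^{1/2-\epsilon}$.
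\end{itemize}
\end{corollary}

Since $\epsilon$ is arbitrary, the numerical factors can be absorbed.
The exponent $1/2$ is optimal in each part (with $n$ even in (b)), since every contraction of the John ellipsoid has norm at most $\sqrt{n}$.

\begin{proof}[Proof of Corollary~\ref{cor.main}]
Given $T$, take the minimizer $\lambda$ in \eqref{eq.few} and put $s:=s_k(T-\lambda I)$.
It suffices to bound $s$ from below.
There is a subspace $F$ of codimension $k-1$ on which $\|Tx-\lambda x\|_2\leq s\|x\|_2$.

For (a), both the range and the kernel of $T$ intersect $F$ nontrivially, so $|1-\lambda|\leq s$ and $|\lambda|\leq s$.
For (b), pick a unit vector $x\in F$ with $Tx\in F$.
Then
\[
1+\lambda^2=\|(T-\lambda I)(T+\lambda I)x\|_2\leq s(s+2|\lambda|)\leq2s^2+\lambda^2.
\]

For (c), the Haar average of $(\operatorname{Tr}T)^2$ is the dimension of the commutant, so some member $T$ has $|\operatorname{Tr}T|\leq1$.
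Its eigenvalues have modulus $1$.
Suppose $\|T\|_X<\frac{1}{10}n^{1/2-\epsilon}$, so that $s<1/10$.
The comparison \eqref{eq.comparison} below gives $\|T\|\leq Cn$, and hence $\|T-\lambda I\|\leq n^2$.
By Weyl's inequality, the product of the moduli of the $j=\lceil n/10\rceil$ largest eigenvalues of $T-\lambda I$ is at most $n^{2k}10^{k-j}\leq5^{-j}$.
As such, at least $0.9n$ eigenvalues of $T$ lie within $1/5$ of $\lambda$.
Then $|\lambda|\geq4/5$ and $|\operatorname{Tr}T|\geq\frac35(0.9n)-0.1n>1$, a contradiction.
\end{proof}

The space $X$ is assembled from the following pieces:

\begin{definition}
A \textit{label} is a linear operator $\Phi=(\Phi',\Phi'')\colon\R^N\rightarrow\R^m\oplus\R^p$ with $\|\Phi\|\leq2$ which has an isometric right inverse.
Labels $\Phi_1,\ldots,\Phi_7$ are \textit{$L$-incomparable} if, whenever $i\neq j$, we have
\[
\|M\|_*\leq L\sqrt{N}
\]
for every $N\times N$ matrix $M$ with columns in $B_1$ which maps $\operatorname{ker}(\Phi_i)$ into $\operatorname{ker}(\Phi_j'')$.
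\end{definition}

For comparison, when $i=j$, one may take $M=I$, which has nuclear norm $N$.
The following is proved in Sections~4--6:

\begin{theorem}
\label{thm.labels}
For every $\epsilon>0$, there is a positive integer $d$ such that, whenever $N$ is sufficiently large and $N/d$ is a perfect square, there are seven $N^\epsilon$-incomparable labels with
\[
p=2\bigg\lfloor\frac{N}{\log^3N}\bigg\rfloor,
\qquad
m=\frac{N}{2}-p.
\]
Their entries can be computed to any inverse polynomial accuracy in deterministic polynomial time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Apply Theorem~\ref{thm.labels} with $\epsilon/2$, taking the largest admissible $N$ for which $n_0:=n-2m-7p$ is nonnegative.
Then $n-2m=O(n/\log^3n)$.

We first choose seven subspaces of $\R^{2m}$.
Put $b:=\lfloor\log m\rfloor$, and index the first $2^b$ coordinates of $\R^m$ by $\{0,1\}^b$.
On these coordinates, let $g_1$ flip the first bit, let $g_2$ change the sign when the first bit is $1$, and let $g_3$ rotate the bits cyclically; all three fix the remaining coordinates.
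Let $g_4$ reverse the order of all $m$ coordinates, and let $g_0:=I$.
Define $J_1,\ldots,J_7\colon\R^m\rightarrow\R^{2m}$ by
\[
J_1u:=(u,0),
\qquad
J_2u:=(0,u),
\qquad
J_{3+l}u:=(u,g_lu)
\quad
(0\leq l\leq4).
\]
The unit ball of $X$ is $\Omega(B_1)$, where $\Omega\colon\R^{n_0}\oplus(\R^N)^7\rightarrow\R^n$ is given by
\[
\Omega(x_0,x_1,\ldots,x_7)
:=\bigg(\sum_{i=1}^7J_i\Phi_i'x_i,\ \Phi_1''x_1,\ \ldots,\ \Phi_7''x_7,\ x_0\bigg).
\]
This matrix has at most $7n$ columns, each of length at most $3$.
It also has an isometric right inverse, since $J_1$ and $J_2$ account for the first $2m$ coordinates.
Hence
\begin{equation}
\label{eq.comparison}
\tfrac{1}{3}\|y\|_2\leq\|y\|_X\leq\sqrt{7n}\,\|y\|_2
\qquad
\forall y\in\R^n.
\end{equation}
The algorithm replaces each column with a rational vector at Euclidean distance at most $1/(2\sqrt{7n})$.
The new ball lies between $1/2$ and $3/2$ times the old one, so operator norms change by a factor of at most $3$, and \eqref{eq.comparison} persists up to constants.
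We may therefore work with $\Omega$ itself.

Take $T$ with $\|T\|_X\leq1$.
Then $T\Omega=\Omega M$ for some $M$ with columns in $B_1$; denote its blocks by $M_{ji}$, where $0\leq i,j\leq7$.
If $x\in\operatorname{ker}(\Phi_i)$ is placed in the $i$th block, then $\Omega Mx=T\Omega x=0$, and so $\Phi_j''M_{ji}x=0$ for each $j\geq1$.
By incomparability,
\[
\|M_{ji}\|_*\leq\nu:=N^{1/2+\epsilon/2}
\qquad
\mbox{for distinct }i,j\in\{1,\ldots,7\}.
\]
Let $\widetilde{T}$ denote the upper left $2m\times2m$ block of $T$, and let $L_i$ be an isometry with $\Phi_iL_iu=(u,0)$.
Then $\widetilde{T}J_i=\sum_{j=1}^7J_j\Phi_j'M_{ji}L_i$.
The term $j=i$ has range in that of $J_i$, and the other terms have nuclear norm at most $C\nu$.
Write $T_{11},T_{12},T_{21},T_{22}$ for the $m\times m$ blocks of $\widetilde{T}$, and multiply on the left by whichever of $[0~~I]$, $[I~~0]$ and $[-g_l~~I]$ annihilates $J_i$.
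This gives
\[
\|T_{21}\|_*\leq C\nu,
\qquad
\|T_{12}\|_*\leq C\nu,
\qquad
\|T_{21}+T_{22}g_l-g_lT_{11}-g_lT_{12}g_l\|_*\leq C\nu.
\]
Taking $l=0$ gives $\|T_{22}-T_{11}\|_*\leq C\nu$, and then $\|T_{11}g_l-g_lT_{11}\|_*\leq C\nu$ for every $l$.

Next, consider the group of operators which act on the first $2^b$ coordinates by $e_a\mapsto\pm(-1)^{a\cdot v}e_{a+u}$, where $u,v\in\mathbb{F}_2^b$, and fix the other coordinates.
Each member $g$ is a word of length at most $3b+4$ in $g_1,g_2,g_3$, and so $\|T_{11}-gT_{11}g^{-1}\|_*\leq C\nu\log N$.
On the first $2^b$ coordinates, the group contains $-I$ and spans all matrices.
As such, the average of $gT_{11}g^{-1}$ is block diagonal with first block $\lambda I$ for some $\lambda\in\R$.
Letting $P$ denote the projection onto these coordinates, we conclude that
\[
\|(T_{11}-\lambda I)P\|_*\leq C\nu\log N.
\]
Conjugating by $g_4$ gives the same estimate for the last $2^b$ coordinates.
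Since $2^b>m/2$, it follows that $\|T_{11}-\lambda I\|_*$, and hence $\|\widetilde{T}-\lambda I\|_*$, is at most $C\nu\log N$.
Finally, $T-\lambda I$ differs from $(\widetilde{T}-\lambda I)\oplus0$ by a matrix of rank at most $2(n-2m)\leq k/2$, and so
\[
s_k(T-\lambda I)
\leq\frac{2}{k}\|\widetilde{T}-\lambda I\|_*
\leq Cn^{-1/2+\epsilon/2}\log^3n
\leq\tfrac{1}{3}n^{-1/2+\epsilon}.
\qedhere
\]
\end{proof}

\section{Sparse matrices with RWP}

In this section, we construct a sparse matrix $\Theta$ with two features: it satisfies RWP, and modulo its row space, every sparse vector has a sparse representative of nearly minimal length.
Throughout, $d$ is a power of $64$ which exceeds a suitable absolute constant, $N/d$ is a perfect square, and $N$ is sufficiently large in terms of $d$.

\subsection{Construction}

Apply Theorem~\ref{thm.kashin} to the orthogonal complements of the three parts of a random orthogonal decomposition of $\R^d$.
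This gives orthogonal projections $P_1+P_2+P_3=I$ of ranks $d/4$, $d/4$ and $d/2$, each satisfying $(\kappa-1)$-WP and hence $\kappa$-RWP, where $\kappa$ is an absolute integer constant.
Rational orthogonal matrices are dense in the orthogonal group, so after increasing $\kappa$, we may take the $P_l$ to be rational.
Since WP can be checked on the vertices of $\operatorname{ker}(P_l)\cap B_1$, an exhaustive search finds such projections in time depending only on $d$.
Put
\[
\delta:=\frac{1}{8\kappa^2},
\qquad
\tau:=\frac{1}{6\kappa},
\qquad
\gamma:=1-\frac{\tau^2}{4},
\]
and assume $d\geq(4/\delta)^{100}$.
By \eqref{eq.sparse},
\begin{equation}
\label{eq.inner}
\|u\|_2\leq2\kappa\|P_lu\|_2
\qquad
\mbox{for every $2\delta d$-sparse $u\in\R^d$ and $l\in\{1,2,3\}$.}
\end{equation}

The Margulis--Gabber--Galil graph is an explicit $8$-regular graph on any square number of vertices, and its nontrivial eigenvalues have modulus at most $5\sqrt{2}<8^{0.95}$ (Theorem~8.2 in~\cite{HooryLW:06}).
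Take a power of it which has degree $d$, on a set $V$ of $N/d$ vertices, and view it as a directed graph with $d$ arcs leaving and $d$ arcs entering each vertex.
Loops and multiple arcs are allowed.
By the expander mixing lemma, the number $e(W)$ of arcs with both ends in $W\subseteq V$ satisfies
\begin{equation}
\label{eq.mixing}
e(W)\leq2d^{0.95}|W|
\qquad
\mbox{whenever }|W|\leq d^{-0.05}|V|.
\end{equation}

We index the coordinates of $\R^N$ by the arcs, and we let $x_v^+,x_v^-\in\R^d$ denote the restrictions of $x$ to the arcs leaving and entering $v$, in any fixed order.
Define $\Theta\colon\R^N\rightarrow(\R^d)^V$ by
\[
(\Theta x)_v:=(P_1+P_2)x_v^++\tau P_2x_v^-.
\]
This is an $N\times N$ matrix with $2d$-sparse rows and $\|\Theta\|\leq2$.
Denote its row space by $A$, and put $\mathcal{Q}:=(\operatorname{ker}P_3)^V$.
For $w\in\mathcal{Q}$, the vector $\Theta^*w$ is formed by placing $w_v$ on the arcs leaving each $v$, and then adding $\tau P_2w_v$ on the arcs entering $v$.
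In particular, $\|\Theta^*w\|_2\geq(1-\tau)\|w\|_2$, and so $A=\Theta^*\mathcal{Q}$ has dimension $N/2$.

\subsection{Robust width}

\begin{lemma}
\label{lemma.rwp}
The matrix $\Theta$ satisfies $\Delta$-RWP with $\Delta=N^{C_1/\log d}$, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Suppose $u,u'\in\R^d$ are $\delta d$-sparse, and put $y:=(P_1+P_2)u+\tau P_2u'$.
Since $P_1y=P_1u$, \eqref{eq.inner} gives $\|u\|_2\leq2\kappa\|y\|_2$.
Then $\tau\|P_2u'\|_2\leq3\kappa\|y\|_2$, and a second application of \eqref{eq.inner} gives
\begin{equation}
\label{eq.local}
\|u\|_2^2+\|u'\|_2^2\leq C\|y\|_2^2.
\end{equation}

Fix $x\in\R^N$ and a set $S$ of at most $N/d$ arcs.
Let $W$ be the set of vertices with more than $\delta d$ leaving arcs in $S$ or more than $\delta d$ entering arcs in $S$, and let $S'$ consist of the arcs of $S$ with both ends in $W$.
Then $|W|\leq2|S|/(\delta d)$, so \eqref{eq.mixing} applies and gives $|S'|\leq d^{-0.04}|S|$.
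Every arc of $S\setminus S'$ has an end outside $W$.
Summing \eqref{eq.local} over $v\notin W$ for the vector $x_S$ therefore gives
\[
\|x_{S\setminus S'}\|_2\leq C\|\Theta x_S\|_2\leq C\big(\|\Theta x\|_2+2\|x_{S^c}\|_2\big).
\]
Thus, replacing $S$ with $S'$ multiplies $\|x_{S^c}\|_2+\|\Theta x\|_2$ by at most an absolute constant.
Start with the indices of the $N/d$ largest entries of $x$, for which $\|x_{S^c}\|_2\leq\sqrt{d/N}\|x\|_1$.
After at most $1+25\log N/\log d$ replacements, the set is empty.
The factor $\sqrt{d}$ is absorbed for large $N$.
\end{proof}

\subsection{Sparse representatives}

For a set $S$ of arcs, let $W(S)$ denote the set of vertices all of whose incident arcs lie in $S$.
We say $S$ is \textit{closed} if every vertex outside $W(S)$ has at most $\delta d$ leaving arcs in $S$.

\begin{lemma}
\label{lemma.closure}
Every set $S$ of at most $N/d$ arcs is contained in a closed set of size at most $5|S|/\delta$.
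\end{lemma}

\begin{proof}
Start with $W=\emptyset$.
While some $v\notin W$ has more than $\delta d$ leaving arcs in the current set, add $v$ to $W$ and add all of its incident arcs to the set.
Each leaving arc which counted toward this step either lies in $S$ or enters an earlier member of $W$.
Hence $\delta d|W|\leq|S|+e(W)$ at all times.
As long as $|W|\leq d^{-0.05}|V|$, \eqref{eq.mixing} gives $e(W)\leq\delta d|W|/2$, and so
\[
|W|\leq\frac{2|S|}{\delta d}\leq d^{-0.05}|V|-1.
\]
By induction, this holds throughout.
The final set is closed and has size at most $|S|+2d|W|$.
\end{proof}

The next lemma allows a closed set $S_0$ of coordinates to be deleted.
In Section~6, these will be the dense rows of a matrix.

\begin{lemma}
\label{lemma.reduce}
Let $S_0$ and $S_1$ be closed, let $\pi x:=x_{S_0^c}$, and put $R:=I-\frac{1}{4}\pi\Theta^*\Theta\pi$.
\begin{itemize}
\item[(a)]
The symmetric matrix $R$ is the identity on $(\pi A)^\perp$ and has norm at most $\gamma$ on $\pi A$.
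\item[(b)]
For every $x$ supported in $S_1$, there exists $z$ supported in $S_1\setminus S_0$ such that
\[
\pi x-z\in\pi A,
\qquad
\|z\|_2\leq\frac{3}{\tau}\operatorname{dist}(z,\pi A).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $S:=S_0\cup S_1$ and $W:=W(S_0)\cup W(S_1)$.
We claim that
\begin{equation}
\label{eq.punctured}
\|(\Theta^*w)_{S^c}\|_2\geq\tau\|w\|_2
\qquad
\mbox{for every $w\in\mathcal{Q}$ which vanishes on $W$.}
\end{equation}
For $v\notin W$, view $w_v$ as a vector on the arcs leaving $v$, and write $w_v=u+u'$, where $u'$ is the part in $S$.
Then $u'$ is $2\delta d$-sparse and $P_3u'=-P_3u$, so \eqref{eq.inner} gives $\|u'\|_2\leq2\kappa\|u\|_2$.
Hence $\|u\|_2\geq\|w_v\|_2/(3\kappa)=2\tau\|w_v\|_2$.
The vectors $u$ for different $v$ have disjoint supports, while the terms on entering arcs have total length at most $\tau\|w\|_2$.
This proves \eqref{eq.punctured}.

The operator $\pi\Theta^*$ annihilates $\mathcal{Q}^\perp$ and the members of $\mathcal{Q}$ supported on $W(S_0)$.
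By \eqref{eq.punctured} in the case $S_1=S_0$, its nonzero singular values lie in $[\tau,2]$, which gives (a).

For (b), write $\pi x=y+\pi\Theta^*w$, where $y\perp\pi A$ and $w\in\mathcal{Q}$ vanishes on $W(S_0)$.
Split $w=w'+w''$, with $w'$ supported on $W(S_1)$ and $w''$ vanishing on $W$, and take
\[
z:=\pi x-\pi\Theta^*w'=y+\pi\Theta^*w''.
\]
The first expression shows that $z$ is supported in $S_1\setminus S_0$.
The second then shows that $\Theta^*w''=-y$ on $S^c$, so $\|w''\|_2\leq\|y\|_2/\tau$ by \eqref{eq.punctured}.
Thus $\|z\|_2\leq(1+2/\tau)\|y\|_2$, and $\|y\|_2=\operatorname{dist}(z,\pi A)$.
\end{proof}

Call two arcs adjacent if they share an end, and let $S^{(\ell)}$ denote the set of arcs within $\ell$ steps of $S$.
Entries of $R$ vanish for nonadjacent arcs, and so
\begin{equation}
\label{eq.locality}
|S_1^{(\ell)}|\leq(4d)^\ell|S_1|,
\qquad
\operatorname{supp}(R^\ell z)\subseteq S_1^{(\ell)}\setminus S_0
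\quad\mbox{whenever}\quad
\operatorname{supp}(z)\subseteq S_1\setminus S_0.
\end{equation}

\section{Labels}

We now define the labels of Theorem~\ref{thm.labels}.
Let $h$ be a large integer, to be chosen in terms of $\epsilon$, and put
\[
d_i:=64^{h^{8-i}}
\qquad
(1\leq i\leq7).
\]
Suppose $N/d_1$ is a perfect square, so that every $N/d_i$ is.
Let $\Theta_i$, $A_i$ and $\Delta_i=N^{C_1/\log d_i}$ be given by Section~4 with $d=d_i$, and let $\Psi_i$ denote the orthogonal projection onto $A_i^\perp$.

Let $\ell_i$ be the least integer with $\gamma^{\ell_i}\leq\tau/(48\Delta_i)$, so that $\ell_i\leq C\log N/\log d_i$ for large $N$.
We have $\log d_i\geq h$ for every $i$, and $\log d_i\geq h\log d_j$ when $i<j$.
As such, there is an absolute integer constant $C_2$ for which $D:=\lceil N^{C_2/h}\rceil$ satisfies
\begin{equation}
\label{eq.D}
4\Delta_i^2\leq D
\quad\mbox{for every }i,
\qquad
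(4d_j)^{\ell_i}\leq D
\quad\mbox{whenever }i<j.
\end{equation}
We may assume $\epsilon<1$, and we fix $h$ so that $D^{80}\leq N^\epsilon$ for large $N$.
From here on, $N$ is sufficiently large in terms of $h$.
In particular, $D$ exceeds any given quantity of size $N^{o(1)}$.

Put $q:=\lfloor N/\log^3N\rfloor$, so that $p=2q$.
By Theorem~\ref{thm.glr}, after shrinking the null space if necessary, there is an explicit $q\times N$ matrix $\Gamma$ with orthonormal rows which satisfies $\Delta_0$-RWP with $\Delta_0=N^{o(1)}$.
For each $i$, pick an isometry $U_i\colon\R^q\rightarrow A_i^\perp\cap\operatorname{ker}(\Gamma)$, and define
\[
\sigma_i:=D^{-5i},
\qquad
\widetilde{\Phi}_i:=\Psi_i-\sigma_iU_i\Gamma(I-\Psi_i),
\qquad
\Xi_i:=(I+\sigma_iU_i\Gamma)\Theta_i^*.
\]
Then $\widetilde{\Phi}_i$ has norm at most $2$, takes values in $A_i^\perp$, and is the identity there.
Also,
\begin{equation}
\label{eq.relations}
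\widetilde{\Phi}_i\Xi_i=0,
\qquad
\|\Xi_i-\Theta_i^*\|\leq2\sigma_i,
\qquad
\|\Xi_i\|\leq3.
\end{equation}
In words, the columns of $\widetilde{\Phi}_i$ satisfy the short relations listed in $\Theta_i$ to accuracy about $\sigma_i$.

Choose a $p$-dimensional subspace $F_i\subseteq A_i^\perp$ containing the ranges of $\Psi_i\Gamma^*$ and $U_i$.
Use orthonormal bases to identify $A_i^\perp\cap F_i^\perp$ with $\R^m$ and $F_i$ with $\R^p$.
Under this identification, $\widetilde{\Phi}_i$ becomes a label $\Phi_i=(\Phi_i',\Phi_i'')$.
All of the subspaces above can be chosen rational and found by exact linear algebra, and each orthonormal basis is obtained by normalizing a rational orthogonal basis.
As such, the labels are computable as claimed.

Our choice of $F_i$ ensures that both
\[
\Gamma\widetilde{\Phi}_ix=\Gamma\Psi_ix
\qquad\mbox{and}\qquad
U_i^*\widetilde{\Phi}_ix=U_i^*\Psi_ix+\sigma_i\Gamma\Psi_ix-\sigma_i\Gamma x
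\]
have length at most $\|\Phi_i''x\|_2$.
Hence, for every $x\in\R^N$,
\begin{equation}
\label{eq.private}
\|\Gamma\Psi_ix\|_2\leq\|\Phi_i''x\|_2,
\qquad
\sigma_i\|\Gamma x\|_2\leq\|\Phi_i''x\|_2+2\|\Psi_ix\|_2.
\end{equation}
The following lemma collects the lower bounds we need.
Part (d) says that no short relation holds much more accurately than those in \eqref{eq.relations}.

\begin{lemma}
\label{lemma.lower}
For every $i$ and every $N/D$-sparse $x\in\R^N$, we have
\begin{itemize}
\item[(a)]
$\|x\|_2\leq2\Delta_i\|\Theta_ix\|_2$,
\item[(b)]
$\|x\|_2\leq D\|\Gamma x\|_2$,
\item[(c)]
$\|\Psi_ix\|_2\leq D\|\Gamma\Psi_ix\|_2$, and
\item[(d)]
$\|x\|_2\leq D^{5i+3}\|\Phi_i''x\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{eq.sparse}.
For (c), apply Lemma~\ref{lemma.closure} to the support of $x$, and then Lemma~\ref{lemma.reduce} with $S_0=\emptyset$.
This gives a $5N/(\delta D)$-sparse $z$ with $\Psi_iz=\Psi_ix$ and $\|z\|_2\leq(3/\tau)\|\Psi_ix\|_2$.
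For every $\ell$, we have $\|R^\ell z\|_2\leq\|z\|_2$ and $\|R^\ell z-\Psi_iz\|_2\leq\gamma^\ell\|z\|_2$.
By \eqref{eq.locality} and Cauchy--Schwarz,
\[
\frac{\|\Psi_ix\|_1}{\sqrt{N}}
\leq\Bigg(\sqrt{\frac{5(4d_i)^\ell}{\delta D}}+\gamma^\ell\Bigg)\frac{3}{\tau}\|\Psi_ix\|_2.
\]
Take the least $\ell$ with $\gamma^\ell\leq\tau/(12\Delta_0)$.
Then $\ell=o(\log N)$, so $(4d_i)^\ell=N^{o(1)}$, and the right-hand side is at most $\|\Psi_ix\|_2/(2\Delta_0)$.
The robust width property of $\Gamma$ now gives $\|\Psi_ix\|_2\leq2\Delta_0\|\Gamma\Psi_ix\|_2$.

For (d), combine (c) with \eqref{eq.private} to get $\sigma_i\|\Gamma x\|_2\leq3D\|\Phi_i''x\|_2$, and then apply (b).
\end{proof}

\section{A proof that the labels are incomparable}

There are two obstructions to mapping label $i$ to label $j$.
When $j<i$, the short relations of the source are too accurate for the target.
When $j>i$, the projection $\Psi_j$ of the target is too well approximated by sparse matrices, compared with the robust width constant $\Delta_i$ of the source.
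We treat these in turn.

Throughout this section, $M$ is an $N\times N$ matrix with columns in $B_1$, and $t$ is an integer with $1\leq t\leq N/D^5$.
Keeping the $t$ largest entries of each column, we write
\[
M=M^\circ+E,
\qquad
\|E\|_F\leq\xi:=\sqrt{N/t},
\]
where $M^\circ$ has $t$-sparse columns.

\subsection{Accurate relations}

\begin{lemma}
\label{lemma.accurate}
Suppose $\|\Lambda\|\leq2$ and $\|x\|_2\leq D^{5i-2}\|\Lambda x\|_2$ for every $N/D$-sparse $x$.
Then one can delete at most $Dt$ rows of $M$ so that the remainder has Frobenius norm at most
\[
D^{5i}\big(\xi+\|\Lambda M\Xi_i\|_F\big).
\]
\end{lemma}

\begin{proof}
Let $S$ index the rows of $M^\circ$ with more than $N/D$ nonzero entries, so that $|S|\leq Dt$.
Write $M^\circ=Z+H$, where $H$ consists of the rows in $S$ and $Z$ of the others, and put
\[
G:=Z\Theta_i^*+H\Xi_i.
\]
Each column of $G$ has at most $2d_it+Dt\leq N/D$ nonzero entries.
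By \eqref{eq.relations},
\[
\|M\Xi_i-G\|_F
=\|Z(\Xi_i-\Theta_i^*)+E\Xi_i\|_F
\leq2\sigma_i\|Z\|_F+3\xi.
\]
The two terms of $G$ occupy disjoint rows.
Applying Lemma~\ref{lemma.lower}(a) to the rows of $Z$, and then the hypothesis to the columns of $G$, we get
\[
\|Z\|_F
\leq D\|Z\Theta_i^*\|_F
\leq D\|G\|_F
\leq D^{5i-1}\big(\|\Lambda M\Xi_i\|_F+4\sigma_i\|Z\|_F+6\xi\big).
\]
The coefficient of $\|Z\|_F$ on the right is $4/D\leq1/2$, and so $\|Z\|_F\leq12D^{5i-1}(\xi+\|\Lambda M\Xi_i\|_F)$.
The rows of $M$ outside $S$ have Frobenius norm at most $\|Z\|_F+\xi$, which gives the result.
\end{proof}

\subsection{Nearly sparse projections}

\begin{lemma}
\label{lemma.decay}
Suppose $i<j$ and $\Gamma\Psi_jM\Xi_i=0$.
Then $\|\Psi_jM\Xi_i\|_F\leq D^2\xi$.
\end{lemma}

\begin{proof}
We index the rows of $M$ by the arcs of the graph of degree $d_j$, and we apply Lemmas~\ref{lemma.closure} and~\ref{lemma.reduce} in that graph.
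Put $\ell:=\ell_i$.
For each $a\in\{1,\ldots,N\}$, let $S_a$ be a closed set of size at most $5t/\delta$ containing the support of the $a$th column of $M^\circ$.
By \eqref{eq.locality} and \eqref{eq.D}, we have $|S_a^{(\ell)}|\leq5Dt/\delta$.
As such, at most $5D^2t/\delta$ arcs lie in more than $N/D$ of the sets $S_a^{(\ell)}$.
Let $S_0$ be a closed set of size at most $25D^2t/\delta^2$ containing these arcs, and take the corresponding $\pi$ and $R$.

Apply Lemma~\ref{lemma.reduce}(b) to the $a$th column of $M^\circ$, with the closed sets $S_0$ and $S_a$, and let $Z$ be the matrix with the resulting columns $z_a$.
Each column of $M^\circ-Z$ is the sum of a member of $A_j$ and a vector supported in $S_0$.
Hence
\[
\Psi_jM=\Psi_j(Z+H+E)
\]
for some matrix $H$ with $\pi H=0$.
As before, put
\[
G:=Z\Theta_i^*+H\Xi_i,
\qquad
\beta:=2\sigma_i\|Z\|_F+3\xi,
\]
so that \eqref{eq.relations} gives
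\begin{equation}
\label{eq.close}
\|\Psi_jM\Xi_i-\Psi_jG\|_F\leq\beta.
\end{equation}
The hypothesis then implies $\|\Gamma\Psi_jG\|_F\leq\beta$.
Each column of $G$ has at most $10d_it/\delta+|S_0|\leq D^3t\leq N/D$ nonzero entries, and so Lemma~\ref{lemma.lower}(c) gives
\begin{equation}
\label{eq.G}
\|\Psi_jG\|_F\leq D\beta.
\end{equation}

It remains to bound $\beta$.
Since $Z\Theta_i^*=\pi G$, \eqref{eq.G} shows that $Z\Theta_i^*$ is within Frobenius distance $D\beta$ of a matrix with columns in $\pi A_j$.
By Lemma~\ref{lemma.reduce}(a),
\begin{equation}
\label{eq.upper}
\|R^\ell Z\Theta_i^*\|_F\leq D\beta+2\gamma^\ell\|Z\|_F.
\end{equation}
On the other hand, $\|R^\ell z_a\|_2\geq\operatorname{dist}(z_a,\pi A_j)\geq(\tau/3)\|z_a\|_2$ for every $a$.
Moreover, $R^\ell z_a$ is supported in $S_a^{(\ell)}\setminus S_0$ by \eqref{eq.locality}, so our choice of $S_0$ makes every row of $R^\ell Z$ an $N/D$-sparse vector.
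Applying Lemma~\ref{lemma.lower}(a) to these rows, followed by \eqref{eq.upper} and the definition of $\ell_i$, gives
\[
\frac{\tau}{3}\|Z\|_F
\leq\|R^\ell Z\|_F
\leq2\Delta_i\|R^\ell Z\Theta_i^*\|_F
\leq D^2\beta+\frac{\tau}{12}\|Z\|_F.
\]
Thus $\|Z\|_F\leq D^3\beta$.
Since $\sigma_i\leq D^{-5}$, the definition of $\beta$ now gives $\beta\leq2D^{-2}\beta+3\xi$, and so $\beta\leq6\xi$.
Finally, \eqref{eq.close} and \eqref{eq.G} give $\|\Psi_jM\Xi_i\|_F\leq(D+1)\beta\leq D^2\xi$.
\end{proof}

We now combine the two lemmas:

\begin{proof}[Proof of Theorem~\ref{thm.labels}]
Take $d=d_1$ and the labels of Section~5.
Suppose $i\neq j$ and $M$ maps $\operatorname{ker}(\Phi_i)$ into $\operatorname{ker}(\Phi_j'')$.
Then $\Phi_j''M\Xi_i=0$ by \eqref{eq.relations}.

If $j<i$, then $5j+3\leq5i-2$, and so Lemma~\ref{lemma.lower}(d) allows us to apply Lemma~\ref{lemma.accurate} with $\Lambda=\Phi_j''$.
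If $j>i$, then the first part of \eqref{eq.private} gives $\Gamma\Psi_jM\Xi_i=0$.
The second part, together with Lemma~\ref{lemma.decay}, gives
\[
\|\Gamma M\Xi_i\|_F
\leq2\sigma_j^{-1}\|\Psi_jM\Xi_i\|_F
\leq2D^{37}\xi,
\]
and Lemma~\ref{lemma.lower}(b) allows us to apply Lemma~\ref{lemma.accurate} with $\Lambda=\Gamma$.

In either case, for every $1\leq t\leq t_0:=\lfloor N/D^5\rfloor$, one can delete at most $Dt$ rows of $M$ to leave Frobenius norm at most $D^{73}\sqrt{N/t}$.
Let $r_1\geq\cdots\geq r_N$ denote the lengths of the rows of $M$.
At least $Dt$ of the $2Dt$ longest rows survive the deletion, and so $r_{2Dt}\leq D^{73}\sqrt{N}/t$.
Also, $r_1\leq\|M\|_F\leq\sqrt{N}$.
Therefore
\[
\|M\|_*
\leq\sum_{a=1}^Nr_a
\leq2D\sqrt{N}+\sum_{t=1}^{t_0}\frac{2D^{74}\sqrt{N}}{t}+N\cdot\frac{D^{73}\sqrt{N}}{t_0}
\leq D^{80}\sqrt{N}
\leq N^\epsilon\sqrt{N}.
\qedhere
\]
\end{proof}

\section{Discussion}

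This paper gives explicit spaces with few operators, attaining the optimal exponent for the basis constant, for asymmetry, and for complex structures.
The construction falls short of the random one in two respects.
First, it loses a factor of $n^\epsilon$.
Second, it says nothing about projections of rank below $n/\log^2n$, whereas Gluskin's estimates remain nontrivial almost down to rank $\sqrt{n}$.
It is also impractical: the projections in Section~4 are found by a search whose size does not depend on $n$, but grows very quickly with $1/\epsilon$, as does the least admissible $n$.

The restriction on rank comes from the coordinates $\Phi_j''x_j$, which let us examine one label at a time, but which are not tied to the seven subspaces of $\R^{2m}$.
The factor $n^\epsilon$ appears harder to remove.
Lemma~\ref{lemma.decay} depends on the labels having robust width constants of very different sizes, and so our argument cannot make all of these constants bounded.
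This leaves the following:

\begin{problem}
Is there a deterministic polynomial-time construction of $n$-dimensional normed spaces with basis constant at least $c\sqrt{n}$, or even $\sqrt{n}/\log^Cn$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Brenner:67}
S.\ Brenner,
Endomorphism algebras of vector spaces with distinguished sets of subspaces,
J.\ Algebra 6 (1967) 100--114.

\bibitem{CahillM:14}
J.\ Cahill, D.\ G.\ Mixon,
Robust width: A characterization of uniformly stable and robust compressed sensing,
arXiv:1408.4409.

\bibitem{Gluskin:81}
E.\ D.\ Gluskin,
Finite-dimensional analogues of spaces without a basis,
Dokl.\ Akad.\ Nauk SSSR 261 (1981) 1046--1050.

\bibitem{GuruswamiLR:10}
V.\ Guruswami, J.\ R.\ Lee, A.\ Razborov,
Almost Euclidean subspaces of $\ell_1^N$ via expander codes,
Combinatorica 30 (2010) 47--68; arXiv:0709.0887.

\bibitem{GuruswamiLW:08}
V.\ Guruswami, J.\ R.\ Lee, A.\ Wigderson,
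Euclidean sections of $\ell_1^N$ with sublinear randomness and error-correction over the reals,
Proc.\ APPROX--RANDOM (2008) 444--454.

\bibitem{GuruswamiMM:22}
V.\ Guruswami, P.\ Manohar, J.\ Mosheiff,
$\ell_p$-spread and restricted isometry properties of random sparse biregular matrices,
arXiv:2108.13578.

\bibitem{HooryLW:06}
S.\ Hoory, N.\ Linial, A.\ Wigderson,
Expander graphs and their applications,
Bull.\ Amer.\ Math.\ Soc.\ 43 (2006) 439--561.

\bibitem{Indyk:07}
P.\ Indyk,
Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$,
Proc.\ STOC (2007) 615--620.

\bibitem{Kashin:77}
B.\ S.\ Kashin,
Diameters of some finite-dimensional sets and classes of smooth functions,
Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 41 (1977) 334--351.

\bibitem{KomorowskiT:95}
R.\ A.\ Komorowski, N.\ Tomczak-Jaegermann,
Banach spaces without local unconditional structure,
Israel J.\ Math.\ 89 (1995) 205--226.

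\bibitem{LassakS:26}
M.\ Lassak, S.\ J.\ Szarek,
Banach--Mazur distance and related methods of comparing convex bodies,
arXiv:2611.21947.

\bibitem{Mankiewicz:84}
P.\ Mankiewicz,
Finite-dimensional Banach spaces with symmetry constant of order $\sqrt{n}$,
Studia Math.\ 79 (1984) 193--200.

\bibitem{MankiewiczT:03}
P.\ Mankiewicz, N.\ Tomczak-Jaegermann,
Quotients of finite-dimensional Banach spaces; random phenomena,
in: Handbook of the Geometry of Banach Spaces, Vol.~2, North-Holland, 2003, pp.\ 1201--1246.

\bibitem{Pisier:89}
G.\ Pisier,
The Volume of Convex Bodies and Banach Space Geometry,
Cambridge University Press, 1989.

\bibitem{Szarek:83}
S.\ J.\ Szarek,
The finite dimensional basis problem with an appendix on nets of Grassmann manifolds,
Acta Math.\ 151 (1983) 153--179.

\bibitem{Szarek:86}
S.\ J.\ Szarek,
On the existence and uniqueness of complex structure and spaces with ``few'' operators,
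Trans.\ Amer.\ Math.\ Soc.\ 293 (1986) 339--353.

\bibitem{Szarek:06}
S.\ J.\ Szarek,
Convexity, complexity, and high dimensions,
Proc.\ International Congress of Mathematicians, Vol.~II (2006) 1599--1621.

\bibitem{Tanner:81}
R.\ M.\ Tanner,
A recursive approach to low complexity codes,
IEEE Trans.\ Inform.\ Theory 27 (1981) 533--547.

\bibitem{Upfal:94}
E.\ Upfal,
Tolerating a linear number of faults in networks of bounded degree,
Inform.\ and Comput.\ 115 (1994) 312--320.

\end{thebibliography}

\end{document}
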